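\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{setup}[theorem]{Set-up}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\wtilde}{\widetilde}
\DeclareMathOperator{\can}{can}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\N}{N}

\begin{document}

\title[Vojta's inequality in codimension one]{Vojta's inequality in codimension one with asymptotically optimal slope}
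\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the canonical degree of a singular divisor $D$ in a non-uniruled projective manifold $X$ of dimension $n\geq 3$ by the degree of the canonical class of a resolution of $D$. No assumption is made on the Chern classes of $X$. For sequences of divisors with ample limit class, and with multiplicities that are small compared to the degree, we obtain a Vojta inequality with slope $2$. If the orders of vanishing along every fixed flag are small compared to the degree, the slope is $(n-1)/(n-2)$. Special divisors on Shimura varieties show that no slope below $n/(n-1)$ is possible, so the optimal slope for such sequences is $1+1/n+O(1/n^2)$. We also show that it equals $n/(n-1)$ in every dimension if Vojta's conjecture holds for curves on surfaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

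Inequalities between Chern classes are the classical means of comparing the canonical degree of a subvariety with its genus. Let $C$ be a curve of geometric genus $g$ on a minimal surface of general type $S$. Miyaoka \cite{Miy08} proved that
$$K_S\cdot C\leq \bigl(\tfrac32+\varepsilon\bigr)(2g-2)+O(1)$$
if $C$ is smooth. For singular curves he obtained a linear bound under Bogomolov's condition $c_1^2>c_2$ (see \cite{Bog77}), with a coefficient depending on the Chern numbers. We call the coefficient of $2g-2$ in such an inequality its \emph{slope}. The best slope is predicted by the following conjecture, which we state for arbitrary surfaces.

\begin{conjecture}[Vojta]\label{conj}
Let $S$ be a smooth projective surface, $A$ an ample divisor and $\varepsilon>0$. All but finitely many irreducible curves $C\subset S$ satisfy
$$K_S\cdot C\leq (2+\varepsilon)\max\{2g(C)-2,0\}+\varepsilon\, A\cdot C.$$
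\end{conjecture}

Autissier, Chambert-Loir and Gasbarri \cite{ACG} observed that Shimura curves rule out any slope smaller than $2$.

The corresponding problem for divisors in higher dimension was taken up by Lu and Miyaoka \cite{LM}. Rousseau and Taji \cite{RT} identified a gap in their argument, and proved a Miyaoka--Yau inequality for threefold pairs with isolated singularities and movable log-canonical divisor (see also \cite{RT2}). They used it to bound the canonical degree of movable, normal divisors $D$ such that $-K_D$ is pseudoeffective and $(X,D)$ has isolated lc singularities. Finiteness statements of Lang type are now available without conditions on Chern numbers, through the work of OpenAI on Vojta's conjectures; see the account in \cite{GHX1}. For curves of genus at most one, Conjecture~\ref{conj} follows from \cite[Thm.~1.3]{GHX2}. To our knowledge, these methods, which are not used here, do not give slopes close to the optimal ones.

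This paper is concerned with the slope in codimension one. We show that from dimension three onwards there is a slope independent of $X$, even for non-normal divisors. We write $\wtilde D$ for a resolution of a prime divisor $D$.

\begin{theorem}\label{thm:two}
Let $X$ be a non-uniruled projective manifold of dimension $n\geq3$ and $H$ an ample divisor. Let $D_m\subset X$ be prime divisors and $d_m$ positive numbers such that $[D_m]/d_m\to[H]$ in $\N^1(X)_\bR$. If $\mult_xD_m=o(d_m)$ for every $x\in X$, then
$$K_X\cdot D_m\cdot H^{n-2}\ \leq\ 2\,K_{\wtilde D_m}\cdot H^{n-2}+o(d_m).$$
\end{theorem}

The second result shows that the slope tends to $1$ as the dimension grows. The sequence $D_m/d_m$ is called \emph{diffuse} if its successive orders of vanishing along every fixed flag, as in the construction of Newton--Okounkov bodies, tend to zero (Definition~\ref{def:diffuse}).

\begin{theorem}\label{thm:main}
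In the setting of Theorem~\ref{thm:two}, assume that $n=3$ or that $D_m/d_m$ is diffuse. Then
\begin{equation}\label{eq:main}
K_X\cdot D_m\cdot H^{n-2}\ \leq\ \frac{n-1}{n-2}\,K_{\wtilde D_m}\cdot H^{n-2}+o(d_m).
\end{equation}
\end{theorem}

Both statements are special cases of Theorem~\ref{thm:general}, where the limit class need not be ample. The slope in (\ref{eq:main}) exceeds the best possible one by at most $\frac{1}{(n-1)(n-2)}$.

\begin{theorem}\label{thm:sharp}
Let $n\geq 3$.
\begin{enumerate}
\item There are an $n$-fold $X$ with $H=K_X$ ample and a diffuse sequence as in Theorem~\ref{thm:main} such that $K_X\cdot D_m\cdot H^{n-2}=\frac{n}{n-1}K_{\wtilde D_m}\cdot H^{n-2}$ for all $m$.
\item If Conjecture~\ref{conj} holds, then (\ref{eq:main}) holds for diffuse sequences with $\frac{n}{n-1}$ in place of $\frac{n-1}{n-2}$.
\end{enumerate}
\end{theorem}

When the Picard number is one, we can state a consequence without reference to sequences.

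\begin{corollary}\label{cor:lc}
Let $X$ be a projective manifold of general type, of dimension $n\geq 3$ and Picard number one, and let $\mu,\varepsilon>0$. All but finitely many prime divisors $D$ with multiplicity at most $\mu$ at every point satisfy
$$K_X^{n-1}\cdot D\leq(2+\varepsilon)\,K_{\wtilde D}\cdot K_X^{n-2}.$$
In particular this applies to the prime divisors for which $(X,D)$ is lc.
\end{corollary}

We do not reach the slope $n/(n-1)$ unconditionally. Our argument says nothing about surfaces, or about divisors whose multiplicity at a fixed point is comparable to their degree.

The idea of the proof is to intersect the divisors of the sequence with each other. If $j$ immersed hypersurfaces with normal bundles $N_1,\dots,N_j$ meet transversally, their intersection has canonical class $K_X+N_1+\dots+N_j$. The normalized degree $a_j$ of this class should thus be an affine function of $j$. For $j=n-1$ the intersection is a curve, so $a_{n-1}$ is asymptotically non-negative, and this gives $a_1\geq\frac{n-2}{n-1}a_0$.

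Two ingredients make this into a proof. The first, given in Section~\ref{sect:adj}, is an adjunction inequality for two divisors with arbitrary singularities. It replaces ``affine'' by ``concave'', up to an error that comes from non-transversal intersections. The second, given in Section~\ref{sect:tan}, shows that this error is negligible on average. It lifts curves to the projectivized tangent bundle and uses an auxiliary polynomial there. We borrow this device from the work of Ellenberg, Solymosi and Zahl \cite{ESZ} on tangencies of plane curves, and treat the degenerate case with Jouanolou's theorem, as in \cite{Bog77}. The induction on $j$ is carried out in Section~\ref{sect:ind}. Section~\ref{sect:LV} contains the examples, which are the codimension one analogues of those in \cite{ACG}.

\section{Basic definitions and background}

We work over the complex numbers. In this section $Y$ is a projective manifold of dimension $r$ and $A$ is a very ample divisor on $Y$. Degrees are taken with respect to $A$. Pull-backs of divisor classes are usually omitted from the notation.

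\subsection{Canonical classes of cycles}
We regard a cycle class of dimension $s$ as an $s$-linear form on $\N^1(Y)_\bR$. We call such a form \emph{positive} if it is non-negative on nef classes. Positive forms of bounded degree lie in a bounded set.

\begin{definition}
Let $W\subset Y$ be a subvariety of dimension $s+1\geq1$ and $\wtilde W$ a resolution. We define the $s$-linear form $\can(W)$ and the number $h(W)$ by
$$\can(W)\cdot B_1\cdots B_s=K_{\wtilde W}\cdot B_1\cdots B_s,\qquad h(W)=\can(W)\cdot A^s+(s+3)\deg W.$$
Both are independent of the resolution, and we extend them linearly to real cycles.
\end{definition}

If $g$ is the geometric genus of a general curve section of $W$, then
$$h(W)=2g-2+3\deg W\geq\deg W.$$
A general projection to $\bP^{s+1}$ shows that
\begin{equation}\label{eq:eff}
K_{\wtilde W}+(s+2)A\ \text{ is linearly equivalent to an effective divisor.}
\end{equation}
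In particular $\can(D)+rA\cdot D$ is positive for every effective divisor $D$ on $Y$.

\begin{lemma}\label{lem:compare}
Let $\pi:Y'\to Y$ be a morphism of projective manifolds that is birational onto its image. Let $h'$ be defined by a very ample divisor $A'$ on $Y'$. There is a constant $c$ such that $h'(W)\leq c\cdot h(\pi(W))$ for all positive-dimensional subvarieties $W\subset Y'$ not contained in some fixed proper closed subset.
\end{lemma}

\begin{proof}
Choose $q$ with $q\pi^*A\sim A'+F$ and $F$ effective. Assume that $W\not\subset F$ and that $\pi$ is birational on $W$. Let $\dim W=s+1$. Then $(A')^{s+1}\cdot W\leq q^{s+1}\deg\pi(W)$.

On $\wtilde W$, let $C'$ and $C$ be general complete intersection curves for $A'$ and $qA$. The first is cut out, away from $F$, by sections $t_1,\dots,t_s$ of $qA$. For general sections $u_i$ of $qA$, the equations $t_i+\lambda u_i=0$ exhibit $C'$ as a component of a degeneration of $C$. Hence $g(C')\leq g(C)$. The lemma follows, since $2g(C)-2=(K_{\wtilde W}+sqA)\cdot(qA)^s$.
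\end{proof}

\begin{lemma}\label{lem:Z}
Let $X$ be a non-uniruled projective manifold, $H$ an ample divisor and $\tau>0$. There is a proper closed subset $Z_\tau\subset X$ such that $K_{\wtilde W}+\tau H$ is pseudoeffective for every positive-dimensional subvariety $W\not\subset Z_\tau$.
\end{lemma}

\begin{proof}
Let $Z_\tau$ be the union of the rational curves of $H$-degree at most $2\dim X/\tau$. It is a proper closed subset. If $K_{\wtilde W}+\tau H$ is not pseudoeffective, it is negative on a covering family of curves by \cite{BDPP}. By the bend and break theorem of \cite{MM}, $\wtilde W$ is then covered by rational curves of $H$-degree at most $2\dim W/\tau$. Thus $W\subset Z_\tau$.
\end{proof}

\subsection{Sequences of divisors}
The induction requires reducible divisors with real coefficients. To avoid extracting subsequences repeatedly, we fix a non-principal ultrafilter on $\mathbb N$ and take all limits in $m$ along it. Every bounded sequence then has a limit, which is the usual one when the sequence converges.

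\begin{definition}
A sequence $(\Delta_m)$ of effective $\bR$-divisors on $Y$, with $r\geq2$, is \emph{bounded} if $h(\Delta_m)$ is bounded. Its \emph{limit classes} are then
$$\delta=\lim\,[\Delta_m],\qquad \kappa=\lim\,\can(\Delta_m).$$
It has \emph{small multiplicities} if $\lim\mult_y\Delta_m=0$ for every $y\in Y$.
\end{definition}

The limit $\kappa$ exists by (\ref{eq:eff}). If the multiplicities are small, the coefficient in $\Delta_m$ of any fixed prime divisor tends to zero. We may therefore delete finitely many prime divisors from all the $\Delta_m$ without changing $\delta$ or $\kappa$.

\begin{definition}\label{def:diffuse}
\emph{Diffuse} sequences of effective $\bR$-divisors are defined by induction on $r$, with no condition for $r=0$. The sequence $(\Delta_m)$ is diffuse if the following hold for every prime divisor $E\subset Y$.
\begin{enumerate}
\item The coefficient $a_m$ of $E$ in $\Delta_m$ tends to zero.
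\item The pull-back of $(\Delta_m-a_mE)$ to every resolution of $E$ is diffuse.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:diffuse}
Let $(\Delta_m)$ be a diffuse sequence of bounded degree. Then it has small multiplicities and $\lim[\Delta_m]$ is nef. Every sequence $(\Delta_m')$ with $0\leq\Delta'_m\leq\Delta_m$ is diffuse.
\end{lemma}

\begin{proof}
All three claims are clear on a curve, and we use induction on $r$. For a smooth divisor $E$ through $y$ we have $\mult_y\Delta_m\leq a_m+\mult_y\bigl((\Delta_m-a_mE)|_E\bigr)$, which gives the first claim. Every curve $C\subset Y$ lies on a prime divisor $E$ that is smooth at the general point of $C$. Then $C$ lifts to a resolution of $E$, which gives the second claim. The third follows directly from the definition.
\end{proof}

\section{An adjunction inequality for singular divisors}\label{sect:adj}

\begin{setup}\label{setup}
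Let $Y$ be a projective manifold of dimension $r\geq3$ and $A$ a very ample divisor. Let $D\neq D'$ be prime divisors and $\nu:D'^{\nu}\to Y$ the normalization of $D'$. Write $\nu^*D=\sum e_\Gamma\,\Gamma$. We call a component $\Gamma$ \emph{transversal} if $e_\Gamma=1$. In that case $D$ is smooth at the general point of $\nu(\Gamma)$, and $\nu$ is transversal to $D$ at the general point of $\Gamma$.
\end{setup}

\begin{proposition}[Adjunction inequality]\label{prop:adj}
In Set-up~\ref{setup}, let $G=\sum\nu_*\Gamma$, where $\Gamma$ runs over any set of transversal components. Let $R$ be the effective cycle $D\cdot D'-G$. For every product $\gamma$ of $r-3$ nef classes on $Y$ we have
$$\can(G)\cdot\gamma\leq\bigl(\can(D)\cdot D'+\can(D')\cdot D-K_Y\cdot D\cdot D'\bigr)\cdot\gamma+(K_Y+4rA)\cdot R\cdot\gamma .$$
\end{proposition}

\begin{proof}
By linearity and continuity we may assume that $\gamma=A_1\cdots A_{r-3}$ with all $A_i$ very ample. Put $B=\sum A_i$.

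\medskip\noindent\emph{Step 1. (Relative minimal models).}
Let $M\to D$ and $M'\to D'$ be minimal models over $Y$ of $\wtilde D$ and $\wtilde D'$, which exist by \cite{BCHM}. They are terminal, and their canonical divisors are nef over $Y$. Every $K_M$-negative extremal ray is generated by a curve $\ell$ with $-K_M\cdot\ell\leq2\dim M$, by \cite{Kaw91}. Such a curve is not contracted in $Y$, so $A\cdot\ell\geq1$. It follows that
\begin{equation}\label{eq:P}
P=K_M+2rA\quad\text{and}\quad P'=K_{M'}+2rA\quad\text{are nef.}
\end{equation}
Let $V\subset Y$ be the threefold cut out by general members of the $|A_i|$. Terminal varieties are smooth in codimension two, so the preimages $S\subset M$ and $S'\subset M'$ of $V$ are smooth surfaces.

\medskip\noindent\emph{Step 2. (One transversal component).}
Let $\Gamma$ be transversal. The morphism $M\to D$ is an isomorphism over the general point of $\nu(\Gamma)$. Hence the section of $\Gamma$ by $V$ is birational to a reduced curve
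$$C\subset S\times_VS'\subset S\times S'.$$
The fibre product is locally defined in $S\times S'$ by the pull-backs of three equations of the diagonal of $V$. By transversality it is a smooth curve at the general points of $C$. Mapping the Koszul complex of these equations to a free resolution of $\sO_C$ and dualizing, we obtain locally a morphism
$$\omega_C=\mathcal{E}xt^3(\sO_C,\omega_{S\times S'})\longrightarrow\bigl(\omega_S\otimes\omega_{S'}\otimes\omega_V^{-1}\bigr)\big|_C .$$
This construction does not require the equations to form a regular sequence. At general points the morphism is the adjunction isomorphism, so the local morphisms glue. Since $\omega_C$ contains the direct image of $\omega_{\wtilde C}$, we find
$$\deg K_{\wtilde C}\leq(K_S+K_{S'}-K_V)\cdot C=(K_M+K_{M'}-K_Y+B)\cdot C .$$
The Riemann--Hurwitz formula, together with adjunction on a resolution of $\nu(\Gamma)$, gives $\deg K_{\wtilde C}\geq\can(\nu_*\Gamma)\cdot\gamma+B\cdot C$. Therefore
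\begin{equation}\label{eq:one}
\can(\nu_*\Gamma)\cdot\gamma\leq(P+P')\cdot C-(K_Y+4rA)\cdot\nu_*\Gamma\cdot\gamma .
\end{equation}

\medskip\noindent\emph{Step 3. (Summation).}
Let $\Sigma$ be the sum of the curves $C$ over the chosen components. Its push-forward to $S$ is at most the pull-back of $D'$, and its push-forward to $S'$ is at most the pull-back of $D$. By (\ref{eq:P}),
$$(P+P')\cdot\Sigma\leq\bigl(\can(D)\cdot D'+\can(D')\cdot D+4rA\cdot D\cdot D'\bigr)\cdot\gamma .$$
We conclude by summing (\ref{eq:one}) and substituting $G=D\cdot D'-R$.
\end{proof}

\section{Transversality on average}\label{sect:tan}

The degree of the residual cycle $R$ can be read off on a surface section, so we begin with curves on a surface. For distinct irreducible curves $C$ and $C'$, put
$$t(C,C')=\sum_{p\in\wtilde C'}\max\{\ord_pC-1,0\},$$
where $\ord_pC$ is the order at $p$ of the pull-back of $C$ to the normalization $\wtilde C'$. We set $t(C,C)=0$ and extend $t$ bilinearly.

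\begin{proposition}[Few tangencies]\label{prop:tan}
Let $S$ be a smooth projective surface with a very ample divisor $A$. Let $(\Theta_m)$ be a sequence with small multiplicities and $h(\Theta_m)\leq b$, where $b>0$. For every $\varepsilon>0$ there are $\eta>0$ and a curve $Z\subset S$ with the following property. If $\Theta=\sum w_iC_i$ satisfies $0<w_i\leq\eta$, $C_i\not\subset Z$ and $h(\Theta)\leq b$, then
$$\lim t(\Theta,\Theta_m)\leq\varepsilon .$$
\end{proposition}

\begin{proof}
Let $T$ be the threefold of tangent lines to $S$. As $\Omega^1_S(2A)$ is globally generated, $L=\sO_T(1)\otimes\sO_S(3A)$ is very ample. Sections of $L^{a}$ are sections of $\Sym^a\Omega^1_S\otimes\sO_S(3aA)$. Every irreducible curve $C\subset S$ has a tangent lift $\widehat C\subset T$, and $L\cdot\widehat C\leq h(C)$.

\medskip\noindent\emph{Step 1. (Choice of $Z$ and $\eta$).}
For an irreducible surface $W\subset T$, let $\Theta_m^W$ be the part of $\Theta_m$ formed by the curves whose lifts lie in $W$. Call $\lim h(\Theta_m^W)$ the \emph{mass} of $W$. Two distinct surfaces share finitely many curves, so the sum of all masses is at most $b$. Choose surfaces $W_1,\dots,W_s$ of positive mass such that all the other surfaces have total mass at most $\varepsilon/(2b)$.

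Each $W_j$ contains infinitely many lifts, and hence dominates $S$. Let $Z$ be a curve such that all $W_j$ are finite and \'etale over $S\setminus Z$. Choose $\eta$ with $3b\sqrt{\eta b}\leq\varepsilon/2$. From now on $\Theta$ is fixed.

\medskip\noindent\emph{Step 2. (An auxiliary symmetric differential).}
For a large integer $q$, put $\mu_i=\lceil qw_i\rceil$ and $a=\lceil2q\sqrt{\eta b}\,\rceil$. Four general sections of $L$ define a finite morphism $T\to\bP^3$. To make a form of degree $a$ vanish to order $\mu$ along an irreducible space curve of degree $e$, it suffices that its derivatives of order less than $\mu$ in two generically transversal directions vanish on the curve. This imposes at most $\binom{\mu+1}2(ae+1)$ linear conditions. For large $q$ we have
$$\sum_i\binom{\mu_i+1}{2}\bigl(a\,h(C_i)+1\bigr)\leq\frac12\,a\,q^2\eta b+O(q^2)<\frac{a^3}6 .$$
Thus there is a nonzero $\omega\in H^0(T,L^a)$ with multiplicity at least $\mu_i$ along each $\widehat C_i$. We fix such a $q$, with $a/q\leq3\sqrt{\eta b}$, and divide the components $C'$ of $\Theta_m$ into three classes. We may ignore the finitely many curves $C_i$.

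\medskip\noindent\emph{Step 3. (Curves on which $\omega$ does not vanish).}
Take an embedded resolution of the support of $\Theta$, with centres over a finite set $F$, on which the strict transforms of the $C_i$ are smooth and disjoint. If $y=0$ is a local equation of the strict transform of $C_i$, the pull-back of $\omega$ lies in the ideal $(y,dy)^{\mu_i}$. At a point $p\in\wtilde C'$ where $y$ has order $e\geq 1$, the restriction of $\omega$ therefore vanishes to order at least $\mu_i(e-1)$. This restriction is a nonzero section of a line bundle of degree $a\,h(C')$ on $\wtilde C'$.

The orders at $p$ of $C_i$ and of its strict transform agree unless $p$ lies over a point $x\in F$. In that case they differ by at most a fixed multiple of $\ord_p\mathfrak m_x$. Consequently
$$t(\Theta,C')\leq\frac aq\,h(C')+c\sum_{x\in F}\mult_xC',$$
where $c$ depends only on $\Theta$. In the limit, these curves contribute at most $ab/q\leq\varepsilon/2$.

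\medskip\noindent\emph{Step 4. (The other curves with lifts in some $W_j$).}
The lifts contained in $W_j$ are invariant curves of the tautological foliation of $W_j$. There are infinitely many of them, so the foliation has a rational first integral by \cite{Jou}. Hence they have bounded degree, and $t(\Theta,C')$ is bounded on this class.

Near a point $x\notin Z$, each sheet of $W_j$ is a nonsingular line field on $S$, and each branch of $C'$ is a smooth leaf of one of these fields. Suppose that $x$ is a smooth point of $C_i$ and that $\ord_pC_i\geq2$ for some $p$ over $x$. Then the tangent line of $C_i$ at $x$ belongs to $W_j$. If $\widehat C_i\subset W_j$, uniqueness of leaves gives $C'=C_i$, which was excluded. So $x$ lies in the image of the finite set $\widehat C_i\cap W_j$.

Since $C_i\not\subset Z$, it follows that $t(\Theta,C')=0$ unless $C'$ meets a fixed finite set. As the multiplicities are small, this class contributes zero in the limit.

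\medskip\noindent\emph{Step 5. (The remaining curves).}
Their lifts lie in the finitely many components of $\{\omega=0\}$ that differ from the $W_j$. By B\'ezout's theorem, $t(\Theta,C')\leq\deg\Theta\cdot\deg C'\leq b\,h(C')$. By Step~1, these curves contribute at most $\varepsilon/2$.
\end{proof}

\begin{notation}\label{not:G}
Let $(\Delta_m)$ be a bounded sequence on $Y$, with $r\geq3$. Let $Z\subsetneq Y$ be closed and $D\not\subset Z$ a prime divisor. For each component $D'\neq D$ of $\Delta_m$, form the cycles $G$ and $R$ of Proposition~\ref{prop:adj}, using all transversal $\Gamma$ with $\nu(\Gamma)\not\subset Z$. We denote by $G_{D,m}$ and $R_{D,m}$ their sums over $D'$, weighted by the coefficients of $\Delta_m$.
\end{notation}

\begin{proposition}\label{prop:restrict}
Let $(\Delta_m)$ be a bounded sequence on $Y$ with small multiplicities and limit classes $\delta$, $\kappa$, and let $Z\subsetneq Y$ be closed. For every $\varepsilon>0$ there is an effective $\bR$-divisor $\Delta=\sum w_DD$, whose components are components of the $\Delta_m$ not contained in $Z$, such that as $\varepsilon\to0$
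\begin{equation}\label{eq:close}
[\Delta]\to\delta,\qquad\can(\Delta)\to\kappa,\qquad\sum w_D\lim_m\deg R_{D,m}\to0 .
\end{equation}
For every product $\gamma$ of $r-3$ nef classes, we then have
\begin{equation}\label{eq:concave}
\sum w_D\lim_m\can(G_{D,m})\cdot\gamma\ \leq\ 2\,\kappa\cdot\delta\cdot\gamma-K_Y\cdot\delta^2\cdot\gamma+o(1).
\end{equation}
\end{proposition}

\begin{proof}
Let $h(\Delta_m)\leq b$. Only countably many prime divisors occur in the $\Delta_m$. A very general surface section $S$ of $Y$ by members of $|A|$ cuts them in distinct reduced irreducible curves. It preserves $h$ and the multiplicities at points of $S$, and
$$t(D\cap S,D'\cap S)=\sum_\Gamma(e_\Gamma-1)\deg\nu_*\Gamma .$$
Apply Proposition~\ref{prop:tan} to $(\Delta_m|_S)$ and $\varepsilon$. It provides a number $\eta$ and a curve in $S$. Delete from the $\Delta_m$ the finitely many prime divisors that lie in $Z$ or whose sections lie in that curve.

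We take $\Delta=\frac1N(\Delta_{m_1}+\dots+\Delta_{m_N})$, choosing the indices successively. We require the class and the canonical class of $\Delta_{m_i}$ to be within $\varepsilon$ of $\delta$ and $\kappa$, and the components of the earlier terms to have coefficient at most $1/N$ in $\Delta_{m_i}$. All coefficients of $\Delta$ are then at most $(b+1)/N$, which is at most $\eta$ for large $N$.

If $e_\Gamma\geq2$, then $e_\Gamma\leq2(e_\Gamma-1)$. So the non-transversal components contribute at most $2\varepsilon$ to the last sum in (\ref{eq:close}). The other components that enter $R_{D,m}$ map onto one of finitely many subvarieties $B\subset D\cap Z$. They contribute at most $\sum_B\deg B\cdot\mult_B\Delta_m$, which tends to zero. This proves (\ref{eq:close}).

Finally, sum the inequality of Proposition~\ref{prop:adj} over the components of $\Delta$ and $\Delta_m$, and take the limit in $m$. Together with (\ref{eq:close}), this gives (\ref{eq:concave}).
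\end{proof}

\section{Vojta's inequality for sequences of divisors}\label{sect:ind}

We now prove the following more general form of Theorems~\ref{thm:two} and~\ref{thm:main}.

\begin{theorem}\label{thm:general}
Let $X$ be a non-uniruled projective manifold of dimension $n\geq3$ and $H$ an ample divisor. Let $(\Delta_m)$ be a bounded sequence on $X$ with small multiplicities and limit classes $\delta$, $\kappa$. Then
\begin{equation}\label{eq:general}
\kappa\cdot\delta^{k-1}\cdot H^{n-1-k}\ \geq\ \Bigl(1-\frac1k\Bigr)K_X\cdot\delta^k\cdot H^{n-1-k}
\end{equation}
holds for $k=2$. If the sequence is diffuse, it holds for all $1\leq k\leq n-1$.
\end{theorem}

Fix $\tau>0$ and $Z_\tau$ as in Lemma~\ref{lem:Z}. A projective manifold $Y$ with a morphism to $X$ is called \emph{admissible} if this morphism is birational onto a subvariety not contained in $Z_\tau$. For such $Y$, let $Z_Y$ be a proper closed subset that contains the preimage of $Z_\tau$ and outside which $Y\to X$ is an embedding. Resolutions of prime divisors $D\not\subset Z_Y$ are again admissible.

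Let $1\leq k\leq r-1$ and $s\geq1$, and put $l=r-1-k$. We denote by $I(r,k,s)$ the following statement: the limit classes of every bounded diffuse sequence on every admissible $Y$ of dimension $r$ satisfy
$$\kappa\cdot\delta^{k-1}\cdot H^l\ \geq\ \Bigl(1-\frac1s\Bigr)K_Y\cdot\delta^k\cdot H^l-\tau\,\delta^k\cdot H^{l+1}.$$

\begin{proposition}[Inductive step]\label{prop:step}
For $k\geq2$, the statement $I(r-1,k-1,s)$ implies $I(r,k,s+1)$.
\end{proposition}

\begin{proof}
Let $(\Delta_m)$ be a bounded diffuse sequence on an admissible $Y$ of dimension $r$, and let $A$ be very ample on $Y$. By Lemma~\ref{lem:diffuse}, $\delta$ is nef. Put $\gamma=\delta^{k-2}\cdot H^l$.

\medskip\noindent\emph{Step 1. (Truncation).}
For $\Lambda>0$, let $\Delta^\Lambda_m$ be the part of $\Delta_m$ formed by the components $D$ with
\begin{equation}\label{eq:trunc}
h(D)\leq\Lambda\deg D .
\end{equation}
This is a bounded diffuse sequence, with limit classes $\delta_\Lambda$ and $\kappa_\Lambda$. Since $\deg(\Delta_m-\Delta_m^\Lambda)\leq h(\Delta_m)/\Lambda$, the nef classes $\delta_\Lambda$ tend to $\delta$ as $\Lambda\to\infty$. By (\ref{eq:eff}), the form $\kappa-\kappa_\Lambda+rA\cdot(\delta-\delta_\Lambda)$ is positive. So the required inequality for the truncated sequences implies it for $(\Delta_m)$. We may thus assume that all components satisfy (\ref{eq:trunc}) for a fixed $\Lambda$.

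\medskip\noindent\emph{Step 2. (The restricted sequences).}
Let $\Delta=\sum w_DD$ be given by Proposition~\ref{prop:restrict}, with $Z=Z_Y$. For each component $D$, let $Y_D$ be a resolution of the relative minimal model $M\to D$ used in (\ref{eq:P}). Let $\Delta_{D,m}$ be the strict transform of $G_{D,m}$ on $Y_D$.

By Proposition~\ref{prop:adj}, $h(G_{D,m})$ is bounded in $m$. By Lemma~\ref{lem:compare}, $(\Delta_{D,m})$ is therefore a bounded sequence on $Y_D$. Call its limit classes $\delta_D$ and $\kappa_D$.

Let $a_m$ be the coefficient of $D$ in $\Delta_m$. The pull-back of $\Delta_m-a_mD$ to $Y_D$ is the sum of $\Delta_{D,m}$ and an effective divisor with push-forward $R_{D,m}$. Both summands form diffuse sequences by Lemma~\ref{lem:diffuse}. Hence
$$\delta=\delta_D+\beta_D\ \text{ on }Y_D,\qquad\text{with $\delta_D$ and $\beta_D$ nef.}$$
Put $b_D=\beta_D\cdot A^{r-2}=\lim\deg R_{D,m}$. By (\ref{eq:close}), $\sum w_Db_D\to0$ as $\varepsilon\to0$. The statement $I(r-1,k-1,s)$ gives
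\begin{equation}\label{eq:IH}
\kappa_D\cdot\delta_D^{k-2}\cdot H^l\ \geq\ \Bigl(1-\frac1s\Bigr)K_{Y_D}\cdot\delta_D^{k-1}\cdot H^l-\tau\,D\cdot\delta^{k-1}\cdot H^{l+1}.
\end{equation}

\medskip\noindent\emph{Step 3. (Replacing $\delta_D$ by $\delta$).}
Below, $c$ denotes constants independent of $D$ and $\varepsilon$. For large $c$ the classes $cA-\delta$ and $cA-H$ are nef on $Y$, so $cA-\delta_D$ and $cA-\beta_D$ are nef on $Y_D$.

No component of $\Delta_{D,m}$ is contracted in $Y$. By (\ref{eq:eff}), the form $\kappa_D+rA\cdot\delta_D$ is then positive on $Y_D$. Therefore
\begin{equation}\label{eq:left}
\kappa_D\cdot\delta_D^{k-2}\cdot H^l\leq\kappa_D\cdot\gamma+rA\cdot\delta_D\cdot(\delta^{k-2}-\delta_D^{k-2})\cdot H^l\leq\kappa_D\cdot\gamma+c\,b_D .
\end{equation}

Next, let $\theta=(\delta^{k-1}-\delta_D^{k-1})\cdot H^l$. It is a sum of products of nef classes, each containing the factor $\beta_D$. Write $K_{Y_D}=P-2rA+E$, where $P$ is the nef class of (\ref{eq:P}) and $E$ is effective and exceptional over $M$. We have $E\cdot\theta\leq E\cdot\delta^{k-1}\cdot H^l=0$, and so
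$$K_{Y_D}\cdot\theta\leq P\cdot\theta\leq c\,P\cdot\beta_D\cdot A^{r-3}.$$
The Hodge index theorem on a surface section of $Y_D$, applied to the nef classes $P$, $\beta_D$ and $A$, gives
$$P\cdot\beta_D\cdot A^{r-3}\leq\frac{2\,(P\cdot A^{r-2})(\beta_D\cdot A^{r-2})}{\deg D}\leq2(\Lambda+r)\,b_D ,$$
where the last inequality uses (\ref{eq:trunc}). We conclude that
\begin{equation}\label{eq:right}
K_{Y_D}\cdot\delta_D^{k-1}\cdot H^l\geq\can(D)\cdot\delta\cdot\gamma-c\,b_D .
\end{equation}

\medskip\noindent\emph{Step 4. (Conclusion).}
Insert (\ref{eq:left}) and (\ref{eq:right}) into (\ref{eq:IH}), and sum with the weights $w_D$. By (\ref{eq:close}),
$$\sum w_D\,\kappa_D\cdot\gamma\ \geq\ \Bigl(1-\frac1s\Bigr)\kappa\cdot\delta\cdot\gamma-\tau\,\delta^k\cdot H^{l+1}+o(1).$$
The left-hand side is that of (\ref{eq:concave}). Letting $\varepsilon\to0$, we obtain
$$\Bigl(1+\frac1s\Bigr)\kappa\cdot\delta\cdot\gamma\ \geq\ K_Y\cdot\delta^2\cdot\gamma-\tau\,\delta^k\cdot H^{l+1},$$
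which implies $I(r,k,s+1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
On an admissible $Y$, Lemma~\ref{lem:Z} gives
$$\can(D)\cdot H^{r-2}\geq-\tau\,D\cdot H^{r-1}$$
for every prime divisor $D\not\subset Z_Y$. Hence $I(r,1,1)$ holds for all $r\geq2$. By Proposition~\ref{prop:step}, $I(n,k,k)$ holds for $1\leq k\leq n-1$. Letting $\tau\to0$ proves (\ref{eq:general}) for diffuse sequences.

Now assume only that the multiplicities are small. Apply Proposition~\ref{prop:restrict} on $X$, with $Z=Z_\tau$ and $\gamma=H^{n-3}$. No component of $G_{D,m}$ lies in $Z_\tau$. By Lemma~\ref{lem:Z}, the left-hand side of (\ref{eq:concave}) is therefore at least $-\tau\,\Delta\cdot\delta\cdot H^{n-2}$. Letting $\varepsilon\to0$ and then $\tau\to0$ gives (\ref{eq:general}) for $k=2$.
\end{proof}

\subsection{Proof of Theorems~\ref*{thm:two} and~\ref*{thm:main}}
Suppose that, along a subsequence, the asserted inequality fails by at least a fixed positive multiple of $d_m$. Along this subsequence $K_{\wtilde D_m}\cdot H^{n-2}/d_m$ is bounded above. Taking for $A$ a multiple of $H$, we see that $\Delta_m=D_m/d_m$ is a bounded sequence with $\delta=[H]$. This contradicts (\ref{eq:general}), with $k=2$ for Theorem~\ref{thm:two} and $k=n-1$ for Theorem~\ref{thm:main}. \qed

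\section{Remarks on the optimal slope and on finiteness}\label{sect:LV}

\subsection{Proof of Theorem~\ref*{thm:sharp}}
Let $F\neq\bQ$ be a totally real field. Take a quadratic form on $F^{n+2}$ that has signature $(n,2)$ at one real place and is definite at the others. Let $\mathcal D$ be the associated symmetric domain, an open subset of a quadric in $\bP^{n+1}$. The quotient $X$ of $\mathcal D$ by a neat arithmetic group is a projective manifold. The tautological line bundle descends to an ample class $\lambda$ on $X$, and $K_X\equiv n\lambda$.

The hyperplanes orthogonal to the positive vectors of $F^{n+2}$ cut out subdomains of the same type and of dimension $n-1$. Their images form an infinite sequence of distinct totally geodesic prime divisors $D_m\subset X$. The normalization $\wtilde D_m$ is a smooth quotient of the subdomain, so that $K_{\wtilde D_m}\equiv(n-1)\lambda$. This is the equality in the first assertion.

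By the equidistribution theorem of Mozes and Shah \cite{MS}, in the form given by Koziarz and Maubon \cite{KM}, the currents of integration over the $D_m$, divided by their volumes, converge to a multiple of the invariant K\"ahler form. Thus $[D_m]/d_m\to[K_X]$ for suitable $d_m$. As the limit current is smooth, semicontinuity of Lelong numbers gives $\mult_xD_m=o(d_m)$ for every $x\in X$.

It remains to see that the sequence is diffuse. Make the $n$ successive choices of a prime divisor and a resolution in Definition~\ref{def:diffuse}, and let $x\in X$ be the image of the final point. The successive coefficients are the coordinates of a valuation with values in $\bZ^n$, ordered lexicographically, evaluated on a local equation at $x$. By following the analytic branches selected by the final point, we extend this valuation to $\sO^{\mathrm{an}}_{X,x}$. A local equation of $D_m$ is a product of $\mult_xD_m$ equations of hyperplane sections of $\mathcal D$. These all belong to one vector space of germs, of dimension $n+2$, and on its nonzero elements the valuation takes finitely many values. Each coefficient is therefore $O(\mult_xD_m)=o(d_m)$. This proves the first assertion.

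For the second, let $Y$ be an admissible surface in the sense of Section~\ref{sect:ind}. Curves $C\not\subset Z_Y$ satisfy $\max\{2g-2,0\}\leq2g-2+\tau H\cdot C$. Hence Conjecture~\ref{conj} gives $K_Y\cdot\delta\leq2(\kappa+\tau H\cdot\delta)$ for every bounded diffuse sequence on $Y$. This is $I(2,1,2)$. Proposition~\ref{prop:step} then yields $I(n,n-1,n)$. We let $\tau\to0$ and conclude as in the proof of Theorem~\ref{thm:main}. \qed

\subsection{Proof of Corollary~\ref*{cor:lc}}
The divisor $K_X$ is ample, and every prime divisor is numerically a multiple of it. By Theorem~\ref{thm:two} with $H=K_X$, the divisors of multiplicity at most $\mu$ that violate the inequality have bounded degree.

If there were infinitely many of them, they would be dense in some irreducible positive-dimensional subvariety $B$ of the Chow variety. After shrinking $B$, the corresponding divisors have a simultaneous resolution, so $K_{\wtilde D}\cdot K_X^{n-2}$ is constant on $B$. The resolved family over a general curve in $B$ maps generically finitely onto $X$. The ramification formula then shows that $K_{\wtilde D}-K_X|_{\wtilde D}$ is effective for a general member $D$. Hence $K_X^{n-1}\cdot D\leq K_{\wtilde D}\cdot K_X^{n-2}$ on all of $B$, a contradiction.

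Finally, if $(X,D)$ is lc, then $\mult_xD\leq n$ for every $x$. \qed

\begin{remark}
The inequalities (\ref{eq:general}) with $k\geq2$ are empty when $\delta^2\equiv0$. A bounded sequence $D_m/d_m$ of normal divisors with $d_m\to\infty$ has $\delta^2\cdot H^{n-2}=0$, by adjunction. So Theorem~\ref{thm:general} complements the Chern class bound of \cite{RT} for normal divisors and does not contain it. Its content lies in the non-normal case, where the conductor cancels the leading term of the adjunction formula. Writing $\mathrm{Cond}(D_m)$ for the conductor divisor on the normalization of $D_m$, the inequality (\ref{eq:main}) bounds the next term:
$$\mathrm{Cond}(D_m)\cdot H^{n-2}\leq\Bigl(D_m^2+\frac1{n-1}K_X\cdot D_m\Bigr)\cdot H^{n-2}+o(d_m).$$
In the examples of Theorem~\ref{thm:sharp}, equality holds with $1/n$ in place of $1/(n-1)$.
\end{remark}

\end{document}
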